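# A short proof of non-solvability of the $\bar\partial$-equation in a Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of Patyi's theorem that a suitable sum of finite dimensional $l_p$ spaces carries a $C^\infty$-smooth $\bar\partial$-closed $(0,1)$-form that is nowhere $\bar\partial$-exact. The proof applies Hölder's inequality to one explicit function and compares its values on two finite sets. A second choice of the two sets yields such a form on the Hilbert space $l_2$.

## Introduction

Patyi showed in [P, Theorem 1.1] that the Dolbeault lemma for $C^\infty$ forms fails in certain Banach spaces. His proof, the only one known to us, has three stages.

1. It starts from the non-solvable equations of finite smoothness on $l_p$ found by Coeuré (see [M]) and Lempert [L1, Theorem 9.1].
2. It deduces that $\bar\partial$ has no dimension-free estimate on $l_p(\mathbb C^n)$. This step is indirect, and uses smoothing by convolution, the Cauchy–Pompeiu formula, the Arzelà–Ascoli theorem, and elliptic regularity in infinite dimensions.
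3. It adds up finite dimensional forms that violate the estimate more and more badly.

In Section 1 we replace the first two stages by a computation with the function
$$\sum_{j=1}^n z_j^p\log(t^2+|z_j|^2).$$
This function is smooth from the outset. Its $\bar\partial$ is homogeneous in $(z,t)$, which gives the upper bounds. It is constant on each of two finite sets whose means agree on homogeneous polynomials of degree $p$, which gives the lower bound. No non-solvability theorem is quoted, and no singular forms or limits of solutions occur.

Several ideas are borrowed. Forms with separated variables, their estimation by Hölder's inequality, and the use of averaging to control holomorphic corrections come from the Coeuré–Lempert examples. Testing a logarithmic expression on concentrated and on spread-out vectors is also familiar from Kalton and Peck [KP]. The final summation is Patyi's condensation of singularities, which we carry out in full.

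Section 2 is a supplement and is not needed for Section 1. It treats Hilbert space, a case left open in [P], for which we know of no earlier $C^\infty$ example.

## Notation

Banach spaces are complex. We write $B_X(a,r)$ for the open ball in $X$ with center $a$ and radius $r$, and omit $a$ when $a=0$. The space $\mathbb C^n$ with the norm $\|\cdot\|_p$ is $l_p(\mathbb C^n)$, and $e_1,\dots,e_n$ is its standard basis.

A $(0,1)$-form $f$ on an open subset of $X$ is a map into the space of bounded conjugate linear functionals on $X$. Its $k$th real Fréchet derivative $f^{(k)}$ is measured in operator norm. The form is $\bar\partial$-closed if its restrictions to finite dimensional subspaces are. For a function $v$, the form $\bar\partial v$ is the conjugate linear part of $dv$.

## 1. Non-solvability

We study the equation
$$\bar\partial v=f. \tag{1.1}$$
Of a solution $v$ we shall use only that it is continuous and satisfies (1.1) on finite dimensional affine slices.

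Let $Y=l_q$ with $1\le q<\infty$, or $Y=c_0$. The $Y$-sum $X$ of Banach spaces $E_p$ consists of the sequences $x=(x_p)$, $x_p\in E_p$, for which $(\|x_p\|)\in Y$. Its norm is $\|x\|=\|(\|x_p\|)\|_Y$. The projections $\pi_p:X\to E_p$ and the inclusions $I_p:E_p\to X$ have norm $1$, and the finitely supported sequences are dense in $X$.

**Theorem 1.1** (Patyi). *There are integers $n(p)\ge1$, $p=2,3,\dots$, with the following property. For every $Y$ as above, the $Y$-sum $X$ of the spaces $l_p(\mathbb C^{n(p)})$ carries a $\bar\partial$-closed $f\in C^\infty_{0,1}(X)$ such that (1.1) has no solution on any nonempty open subset of $X$.*

*Remark.* The statement in [P] is obtained by restricting $f$ to $B_X(1)$.

**Proposition 1.2.** *Let $p\ge2$ be an integer. For all large $n$ there is a function $u\in C^\infty(E)$ on $E=l_p(\mathbb C^n)$ such that*

*(a) $\|(\bar\partial u)^{(k)}(z)\|\le2^{-p}$ whenever $0\le k<p$ and $\|z\|\le p$;*

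*(b) $\sup_{\|z\|=1/p}|u(z)+h(z)|\ge p$ for every holomorphic function $h$ on $B_E(2/p)$.*

*Proof.* Put $r=1/p$. We take $u=\varepsilon U_t$, where $\varepsilon>0$ is chosen below and
$$U_t(z)=\sum_{j=1}^n z_j^p\log(t^2+|z_j|^2),\qquad 0<t\le n^{-1/p}. \tag{1.2}$$

$1^\circ$ *The upper bound.* We have
$$\bar\partial U_t(z)\xi=\sum_j\varphi(z_j,t)\,\bar\xi_j,\qquad \varphi(w,t)=\frac{w^{p+1}}{t^2+|w|^2}.$$
On $(\mathbb C\times\mathbb R)\setminus\{0\}$ the function $\varphi$ is smooth and positively homogeneous of degree $p-1$. So for $k<p$ its $k$th real derivative in $w$ has norm at most $C(|w|+t)^{p-1-k}$, where $C$ depends only on $p$.

Since $t\le n^{-1/p}$, the vector $(|z_j|+t)_j$ has $l_p$ norm at most $\|z\|+1$. For unit vectors $\eta^1,\dots,\eta^k,\xi\in E$, Hölder's inequality with $p$ factors now gives
$$
\begin{aligned}
\big|(\bar\partial U_t)^{(k)}(z)(\eta^1,\dots,\eta^k)\xi\big|
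&\le C\sum_j(|z_j|+t)^{p-1-k}|\eta^1_j|\cdots|\eta^k_j|\,|\xi_j|\\
&\le C(\|z\|+1)^{p-1-k}.
\end{aligned}
$$
Thus (a) holds with $\varepsilon=2^{-p}(p+1)^{1-p}/C$. This number is independent of $n$ and $t$.

$2^\circ$ *A criterion for (b).* Let $h$ be as in (b), and let $P$ be the homogeneous part of degree $p$ of its Taylor series at $0$. As $u(e^{is}z)=e^{ips}u(z)$ for real $s$, we have
$$u(z)+P(z)=\frac1{2\pi}\int_0^{2\pi}(u+h)(e^{is}z)\,e^{-ips}\,ds,\qquad \|z\|=r.$$
So it suffices to find a point of the sphere $\|z\|=r$ at which $|u+P|\ge p$. Such a point exists under the following condition.

> $(*)$ There are two finite families $A,A'$ of points of norm $r$ such that every holomorphic homogeneous polynomial of degree $p$ has the same mean over $A$ as over $A'$, while the two means of $u$ differ by at least $2p$.

Indeed, the two means of $u+P$ then differ by at least $2p$, so one of them has modulus at least $p$.

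$3^\circ$ *The two sets.* Take $t=n^{-1/p}$ and
$$A=\{re_1,\dots,re_n\},\qquad A'=\{rt(\zeta_1,\dots,\zeta_n):\ \zeta_1^p=\dots=\zeta_n^p=1\}.$$
All these points have norm $r$. The monomial $z_j^p$ has mean $r^p/n$ over both sets. Any other monomial of degree $p$ involves at least two variables, each with an exponent between $1$ and $p-1$. It therefore vanishes on $A$ and has mean zero over $A'$.

On the other hand, $u$ equals $\varepsilon r^p\log(t^2+r^2)$ on $A$ and $\varepsilon r^p\log(t^2+r^2t^2)$ on $A'$. The difference is
$$\varepsilon r^p\log\frac{1+r^2n^{2/p}}{1+r^2},$$
which exceeds $2p$ for all large $n$. This proves $(*)$, and with it Proposition 1.2. $\square$

*Proof of Theorem 1.1.* For each $p\ge2$ choose $n(p)$ and a function $u_p$ on $E_p=l_p(\mathbb C^{n(p)})$ by Proposition 1.2. These choices do not involve $Y$. On the $Y$-sum $X$ of the $E_p$ put
$$f=\sum_p\bar\partial(u_p\circ\pi_p).$$
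By (a), the $k$th derivative of the $p$th term has norm at most $2^{-p}$ on $B_X(R)$ as soon as $p>\max(k,R)$. So the series converges, with all its derivatives, uniformly on bounded sets. Hence $f\in C^\infty_{0,1}(X)$, and $f$ is $\bar\partial$-closed because each term is.

Suppose that $v$ solves (1.1) on a nonempty open set $G$. Pick a finitely supported $a\in G$. By continuity, $|v|$ is bounded by some $M$ on a ball $B_X(a,\varrho)\subset G$. Take $p>M$ so large that $a_p=0$ and $2/p<\varrho$. The pullback of $f$ by $z\mapsto a+I_pz$ is $\bar\partial u_p$, so
$$h(z)=v(a+I_pz)-u_p(z)$$
is holomorphic on $B_{E_p}(2/p)$. But $|u_p+h|\le M<p$ there, contrary to (b). $\square$

## 2. Hilbert space

**Theorem 2.1.** *There is a $\bar\partial$-closed $f\in C^\infty_{0,1}(l_2)$ such that (1.1) has no solution on any nonempty open subset of $l_2$.*

We shall pull back (1.2) by tensor powers of the classical isometric embedding of the real Euclidean plane in $l_p$, $p$ even (see [LV]). The norm of these powers is estimated by the usual tensorization argument (cf. [B]). Both facts are proved below. The growth needed in $(*)$ comes from the additivity of entropy.

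**Proposition 2.2.** *For each even $p\ge2$ there are an integer $d$ and a function $u\in C^\infty(E)$ on $E=l_2(\mathbb C^d)$ satisfying (a) and (b) of Proposition 1.2.*

*Proof.* We keep the numbers $r$ and $\varepsilon$ of Section 1.

$1^\circ$ *A contraction into $l_p$.* Put $\alpha_j=2\pi j/(p+1)$ for $0\le j\le p$. Since $\sum_je^{ik\alpha_j}=0$ for $0<|k|\le p$, every trigonometric polynomial $Q$ of degree at most $p$ satisfies
$$\sum_jQ(s+\alpha_j)=\sum_jQ(\alpha_j),\qquad s\in\mathbb R. \tag{2.1}$$
In particular, there is a $c>0$ such that the functions $w_j(s)=c\cos(s+\alpha_j)$ satisfy $\sum_jw_j(s)^p=1$ for all $s$.

Let $T$ be the matrix with rows $c(\cos\alpha_j,-\sin\alpha_j)$. It sends $(\cos s,\sin s)$ to $(w_j(s))_j$. Hence $\|T(x,y)\|_p=|x+iy|$ for real $x,y$.

Let $T_N=T^{\otimes N}:\mathbb C^d\to\mathbb C^n$, where $d=2^N$ and $n=(p+1)^N$. We claim that
$$\|T_Nz\|_p\le\|z\|_2. \tag{2.2}$$
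For real vectors $a,b$, the triangle inequality in $l_{p/2}$ gives
$$\|a+ib\|_p^2=\|(a_k^2+b_k^2)_k\|_{p/2}\le\|a\|_p^2+\|b\|_p^2. \tag{2.3}$$
As $T_N$ is a real matrix, (2.3) reduces (2.2) to the case of real $z$.

For real $z$ we use induction on $N$, the case $N=0$ being trivial. Split $z=(x,y)$ into halves and put $a=T_{N-1}x$, $b=T_{N-1}y$. Up to the order of its coordinates, $T_Nz$ consists of the blocks $T(a_k,b_k)$. Therefore
$$\|T_Nz\|_p^2=\|a+ib\|_p^2\le\|a\|_p^2+\|b\|_p^2\le\|x\|_2^2+\|y\|_2^2,$$
which proves (2.2).

Define $u=\varepsilon U_t\circ T_N$ with $0<t\le n^{-1/p}$. By (2.2) and step $1^\circ$ of Section 1, $u$ satisfies (a) for all such $N$ and $t$. We also have $u(e^{is}z)=e^{ips}u(z)$. By step $2^\circ$ of Section 1, it remains only to verify $(*)$.

$2^\circ$ *Product vectors.* As $t\to0$, the functions $U_t$ converge pointwise to $U_0(z)=\sum_jz_j^p\log|z_j|^2$, where terms with $z_j=0$ count as zero. For $\theta\in\mathbb R^N$ consider the unit vector
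$$z(\theta)=(\cos\theta_1,\sin\theta_1)\otimes\dots\otimes(\cos\theta_N,\sin\theta_N)\in E.$$
The coordinates of $T_Nz(\theta)$ are the products $w_{j_1}(\theta_1)\cdots w_{j_N}(\theta_N)$. Expanding their logarithms and using $\sum_jw_j^p=1$, we find
$$U_0\big(rT_Nz(\theta)\big)=r^p\Big(\log r^2+\sum_{\nu=1}^NH(\theta_\nu)\Big), \tag{2.4}$$
where
$$H(s)=\sum_jw_j(s)^p\log\big(w_j(s)^2\big).$$

The function $H$ has period $\alpha_1$, and it is not constant. Indeed, since $p+1$ is odd, $w_0$ is the only $w_j$ that vanishes at $s=\pi/2$, and its zero is simple. As $x^p\log(x^2)$ is not smooth at $0$, the function $H$ is not smooth at $\pi/2$. Fix $\beta,\beta'$ with $H(\beta)>H(\beta')$.

$3^\circ$ *The two families.* Let $A$ be the family of points $rz(\theta)$ with
$$\theta\in\{\beta+\alpha_0,\dots,\beta+\alpha_p\}^N,$$
and define $A'$ in the same way with $\beta'$.

If $P$ is a homogeneous polynomial of degree $p$, then $P(rz(\theta))$ is a trigonometric polynomial of degree at most $p$ in each $\theta_\nu$. Applying (2.1) to one variable at a time shows that $P$ has the same mean over $A$ and $A'$.

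By (2.4) and the periodicity of $H$, the difference of the two means of $u$ tends, as $t\to0$, to
$$\varepsilon r^pN\big(H(\beta)-H(\beta')\big).$$
Choose $N$ so that this number exceeds $2p$, and then choose $t$ small enough. Then $(*)$ holds. $\square$

*Proof of Theorem 2.1.* The proof of Theorem 1.1 used only that the functions $u_p$ satisfy (a) and (b), with $p$ running through an infinite set. Apply it with $Y=l_2$ to the spaces and functions of Proposition 2.2 for $p=2,4,6,\dots$. The $l_2$-sum of these spaces is $l_2$. $\square$

The same argument works in $l_q$, $2<q<\infty$, and in $c_0$, for which we put $q=\infty$. Use the orthonormal basis of $\mathbb C^d$ formed by the tensor products of the vectors $(1,\pm i)/\sqrt2$. In this basis every coordinate of $z(\theta)$ has modulus $d^{-1/2}$. The norm $d^{1/2-1/q}\|\cdot\|_q$, computed in these coordinates, dominates the Euclidean norm and equals $1$ at each $z(\theta)$. So the proof of Proposition 2.2 applies unchanged to this norm, and $E$ is now isometric to $l_q(\mathbb C^d)$. It remains to sum with $Y=l_q$ or $Y=c_0$. In $l_1$, by contrast, smooth $\bar\partial$-closed $(0,1)$-forms are locally exact by [L1, Theorem 1.1].

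Finally, [P, Theorem 3.1] states the following. If the unit ball $B$ of a Banach space carries a $C^\infty$ $\bar\partial$-closed $(0,1)$-form that is nowhere exact, then $B\times\mathbb C$ has a $C^\infty$ formally integrable almost complex structure in which no nonempty open set is biholomorphic to an open subset of a Banach space. Combined with Theorem 2.1, this shows that the Newlander–Nirenberg theorem fails for Hilbert manifolds, which answers the closing question of [P].
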